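\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HS}{\mathrm{HS}}
\numberwithin{equation}{section}

\begin{document}

\title[An entangled T(1) theorem in the full range]{A T(1) theorem for entangled Calder\'on-Zygmund forms in the full range of exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exact range of exponents in the T(1) theorem of Kova\v{c} and Thiele for multilinear forms associated with bipartite graphs. It contains all H\"older tuples of finite exponents. We also extend the theorem, in the same range, from perfect dyadic kernels to Calder\'on-Zygmund kernels of any H\"older regularity. Both results come from a sparse bound whose range is optimal up to its boundary. As a consequence, the twisted paraproduct is bounded on $\LL^p\times\LL^q$ for all $1<p,q<\infty$.
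\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The papers \cite{DT}, \cite{Ber}, \cite{Kov2}, \cite{Kov1} drew attention to singular integral forms in which several two-dimensional functions have a variable in common. The basic example is
\begin{equation}\label{eqtwisted}
\int_{\R^4}F_{1,1}(x_1,y_1)F_{1,2}(x_1,y_2)F_{2,1}(x_2,y_1)\,K(x_1,x_2,y_1,y_2)\,dx_1dx_2dy_1dy_2 .
\end{equation}
For $K=\kappa(x_1-x_2,y_1-y_2)$ it is dual to the \emph{twisted paraproduct}
$$ T_\kappa(F,G)(x,y):=\mathrm{p.v.}\int_{\R^2}F(x-s,y)G(x,y-t)\kappa(s,t)\,dsdt . $$
In general the variables are the vertices of a bipartite graph and the functions are attached to its edges. Kova\v{c} and Thiele \cite{KT} characterized boundedness of these \emph{entangled} forms by testing conditions in the spirit of David and Journ\'e \cite{DJ}. Their theorem has two restrictions. Each exponent must exceed a threshold, roughly the size of the larger vertex class in its component of the graph. Moreover, the kernel must be a perfect dyadic one.

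Both restrictions have persisted. Stip\v{c}i\'c \cite{Sti} proved sparse and weighted bounds for dyadic forms associated with hypergraphs whose components are complete. For graphs his thresholds are those of \cite{KT}, and he records the continuous T(1) theorem as an open problem. For convolution kernels, Durcik \cite{Dur} bounded the form associated with the four-cycle when all exponents exceed $2$, and Durcik, Slav\'ikov\'a, and Thiele \cite{DST} proved sparse bounds for cubical forms, with the same threshold in the planar case. The operator $T_\kappa$ is known to map $\LL^p\times\LL^q$ to $\LL^r$ when $1<p,q<\infty$ and $1/r=1/p+1/q>1/2$, by the work of Kova\v{c} \cite{Kov2} and Bernicot \cite{Ber}. Lin and Slav\'ikov\'a \cite{LS} list as open whether such a bound holds for any $r\geq2$.

Our main result, Theorem \ref{thmmain}, removes both restrictions. The only remaining condition on the exponents is that their reciprocals sum to less than $1$ around each vertex, and this condition is necessary. In particular, $T_\kappa$ is bounded for $2\leq r<\infty$ as well.

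The main case is that of a function $H$ with bounded averages and a large supremum $L$. The Cauchy-Schwarz and telescoping argument of \cite{Kov2}, \cite{Kov1} loses a fixed power of $L$, while we can only afford $L^\varepsilon$. We regard $H$ as a matrix and build a Bellman function from the resolvent $(1-cHH^*)^{-1}$. It controls a perturbation of the desired square function with almost no loss. A finite difference in $c$ makes the perturbation so small that the older argument can absorb it. Resolvents with a parameter were used for the matrix Carleson embedding theorem by Nazarov, Pisier, Treil, and Volberg \cite{NPTV} and by Culiuc and Treil \cite{CT}, and that analogy guided us. Our estimate is uniform over rectangles of any eccentricity, which is what lets us reach continuous kernels.

We stay with bipartite graphs and functions of two variables. Bounds at the symmetric point for the triangular Hilbert transform, a non-bipartite form, were recently announced in \cite{OAI}. We understand that matrix trace energies appear there too, but we use no result of that work. Twisted paraproducts in four or more dimensions, for which no bounds are known \cite{DFR}, are not covered by our argument.

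\section{Formulation of the results}

We write $A\lesssim B$ if $A\leq CB$. The constant may depend on the graph, on the exponents, on the parameters $\gamma,\varepsilon$ below, and on the constants in the hypotheses. Squares have sides parallel to the axes, $\ell(Q)$ is the side length of $Q$, and $CQ$ is its concentric dilate. The average of $F$ over a set $S$ is $[F]_S$. We put the variable in the subscript when needed.

Fix a bipartite graph without isolated vertices, with vertex classes $X,Y$ and edge set $E\subseteq X\times Y$. Assume $m:=|X|\geq2$ and $n:=|Y|\geq 2$, and put $V:=X\cup Y$, $N:=m+n$. For $z=(z_v)_{v\in V}\in\R^N$ and $e=(u,v)\in E$ write $z_e:=(z_u,z_v)$. The \emph{diagonal} $D$ consists of the points $z$ that are constant on $X$ and constant on $Y$. Let $\rho(z)$ be the distance from $z$ to $D$.

A \emph{kernel} is a measurable function $K\colon\R^N\to\mathbb{C}$ with
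\begin{equation}\label{eqsize}
|K(z)|\lesssim\rho(z)^{2-N}.
\end{equation}
As in \cite{KT}, we assume that $K$ is bounded and compactly supported, and no constant will depend on these two properties. We consider two classes.
\begin{itemize}
\item $K$ is \emph{perfect dyadic} if it is constant on each dyadic cube disjoint from $D$.
\item $K$ is \emph{continuous} if, for a fixed $0<\gamma<1$,
\begin{equation}\label{eqholder}
|K(z)-K(z')|\lesssim|z-z'|^\gamma\rho(z)^{2-N-\gamma}\quad\text{whenever }|z-z'|\leq\rho(z)/2 .
\end{equation}
\end{itemize}
The \emph{admissible} squares are the dyadic squares in the first case and all squares in the second. We set $\|b\|_{\mathrm{BMO}}:=\sup_Q[|b-[b]_Q|]_Q$, with $Q$ admissible.

For bounded compactly supported functions $F_e$ on $\R^2$ define
$$ \mathbf{F}(z):=\prod_{e\in E}F_e(z_e),\qquad \Lambda\big((F_e)_{e\in E}\big):=\int_{\R^N}K(z)\mathbf{F}(z)\,dz . $$
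Let $\pi_e\Phi$ be the \emph{marginal} of a function $\Phi$ on the edge $e$, that is, the function of $z_e$ obtained by integrating out the other $N-2$ variables. The operators dual to $\Lambda$ are
$$ T_e\big((F_{e'})_{e'\neq e}\big):=\pi_e\Big(K\prod_{e'\neq e}F_{e'}(z_{e'})\Big), $$
and we abbreviate $b_e:=T_e(\one_{\R^2},\ldots,\one_{\R^2})=\pi_eK$.

\begin{theorem}[Entangled T(1) theorem in the full range]\label{thmmain}
Let $1<p_e\leq\infty$ satisfy $\sum_{e\in E}1/p_e=1$, and let $K$ be a perfect dyadic or a continuous kernel.
\begin{itemize}
\item[(a)] Suppose that
\begin{equation}\label{eqrange}
\sum_{e\ni v}\frac1{p_e}<1\quad\text{for each }v\in V.
\end{equation}
If, for all admissible $Q$ and all $e\in E$,
\begin{equation}\label{eqtesting}
|\Lambda(\one_Q,\ldots,\one_Q)|\lesssim|Q|\quad\text{and}\quad\|b_e\|_{\mathrm{BMO}}\lesssim1,
\end{equation}
then
\begin{equation}\label{eqestimate}
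\big|\Lambda\big((F_e)_{e\in E}\big)\big|\lesssim\prod_{e\in E}\|F_e\|_{\LL^{p_e}(\R^2)} .
\end{equation}
\item[(b)] Conversely, \eqref{eqestimate} implies \eqref{eqtesting}.
\item[(c)] If \eqref{eqrange} fails, then in each of the two classes there are kernels that satisfy the kernel bounds and \eqref{eqtesting} uniformly, while the best constants in \eqref{eqestimate} are unbounded.
\end{itemize}
\end{theorem}

Since $m,n\geq2$, no vertex meets every edge. Thus \eqref{eqrange} is automatic when all $p_e$ are finite.

As in \cite{KT}, Conditions \eqref{eqtesting} are equivalent to the local conditions
\begin{equation}\label{eqlocal}
\|T_e(\one_Q,\ldots,\one_Q)\|_{\LL^1(Q)}\lesssim|Q|\quad\text{for all admissible $Q$ and all $e\in E$}.
\end{equation}
We verify this in Section \ref{secnecessity} and use it freely before then. A family $\mathcal S$ of squares is \emph{sparse} if its members $Q$ contain pairwise disjoint subsets of measure at least $|Q|/2$; see \cite{CDO} for sparse domination of multilinear forms.

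\begin{theorem}[Entangled T(1) theorem, sparse formulation]\label{thmsparse}
Let $1<r_e<\infty$ satisfy $\sum_{e\ni v}1/r_e<1$ for each $v\in V$. If a perfect dyadic or continuous kernel satisfies \eqref{eqlocal}, then
\begin{equation}\label{eqsparse}
\big|\Lambda\big((F_e)_{e\in E}\big)\big|\lesssim\sup_{\mathcal S\text{ sparse}}\ \sum_{Q\in\mathcal S}|Q|\prod_{e\in E}\big[|F_e|^{r_e}\big]_Q^{1/r_e}.
\end{equation}
The statement is false if $\sum_{e\ni v}1/r_e>1$ for some $v$.
\end{theorem}

Theorem \ref{thmsparse} implies Part (a) of Theorem \ref{thmmain}. Indeed, \eqref{eqrange} allows us to choose $r_e<p_e$. The right hand side of \eqref{eqsparse} is at most $2\int\prod_e(\mathrm{M}|F_e|^{r_e})^{1/r_e}$, where $\mathrm M$ is the Hardy-Littlewood maximal operator, and H\"older's inequality applies.

Let us specialize to convolution kernels.

\begin{corollary}\label{cortwisted}
Let $\kappa$ be a distribution on $\R^2$ whose Fourier transform is a function satisfying $|\partial^a\widehat\kappa(\xi)|\leq|\xi|^{-|a|}$ for $\xi\neq0$ and $|a|\leq4$. If $1<p,q,r<\infty$ and $1/r=1/p+1/q$, then
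$$ \|T_\kappa(F,G)\|_{\LL^r}\lesssim\|F\|_{\LL^p}\|G\|_{\LL^q}. $$
The form with kernel $\kappa(x_1-x_2,y_1-y_2)$ associated with the four-cycle satisfies \eqref{eqestimate} for all H\"older tuples of finite exponents.
\end{corollary}

Here the operator and the form are defined on test functions through the multiplier $\widehat\kappa$. Together with the results of \cite{Kov2} and \cite{Ber} for $r\leq1$, this bounds smooth twisted paraproducts for all $1<p,q<\infty$.

Section \ref{secsufficiency} reduces \eqref{eqsparse} to a square function estimate on a single tree, which is proved in Section \ref{sectree}. Section \ref{secrange} contains the counterexample and the proof of Corollary \ref{cortwisted}. Section \ref{secnecessity} deals with the testing conditions.

\section{Sufficiency of the testing conditions}\label{secsufficiency}

For a square $Q=I\times J$ put $\widehat Q:=I^X\times J^Y\subseteq\R^N$. On $Q$ we have $T_e(\one_Q,\ldots,\one_Q)=\pi_e(K\one_{\widehat Q})$. Let $z^e$ be the point of $D$ that has the same two $e$-coordinates as $z$. Then $\rho(z)$ is comparable to $|z-z^e|$, which is a Euclidean distance in the $N-2$ variables outside $e$. For each fixed $C$ it follows that
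\begin{equation}\label{eqboundary}
\int_{\{z\in\widehat{CQ}\setminus\widehat Q\,:\,z_e\in Q\}}|K|\lesssim\int_Q\log\frac{2\ell(Q)}{\operatorname{dist}(z_e,\partial Q)}\,dz_e\lesssim|Q| .
\end{equation}

\subsection{Model paraproducts}
We use the three dyadic grids
$$ \big\{2^j\big([0,1)+i+(-1)^ja/3\big):i,j\in\mathbb Z\big\},\qquad a=0,1,2. $$
Choosing one for each axis gives nine grids of squares. Fix one of them, $\mathcal C$. Let $\mathbf h_I$ equal $1$ on the left half of $I$ and $-1$ on the right half, and write $\langle f\rangle_I:=[f\mathbf h_I]_I$. For $Q\in\mathcal C$, $v\in V$, and $k\geq0$, let $\Delta^v_{Q,k}$ be the operator $f\mapsto\sum_{|I|=2^{-k}\ell(Q)}\langle f\rangle_I\mathbf h_I$ acting in the variable $z_v$ on $\widehat Q$. Put
$$ d^v_{Q,k}:=\Delta^v_{Q,k}\prod_{e\ni v}F_e(z_e). $$

A \emph{cancellative} paraproduct is given by two distinct non-adjacent vertices $u,v$ and integers $k,l\geq0$. Its terms are
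\begin{equation}\label{eqC}
\mathcal A_Q:=\Big[|d^u_{Q,k}|\,|d^v_{Q,l}|\prod_{e\not\ni u,\ e\not\ni v}|F_e(z_e)|\Big]_{\widehat Q}=\big[|\Delta^u_{Q,k}\Delta^v_{Q,l}\mathbf F|\big]_{\widehat Q}.
\end{equation}
A \emph{non-cancellative} paraproduct is given by adjacent vertices $u,v$, an integer $k\geq0$, and functions $g_Q$ of one variable. Its terms are
\begin{equation}\label{eqNC}
\mathcal A_Q:=\Big[|g_Q(z_u)|\,|d^v_{Q,k}|\prod_{e\not\ni v}|F_e(z_e)|\Big]_{\widehat Q}=\big[|g_Q(z_u)\Delta^v_{Q,k}\mathbf F|\big]_{\widehat Q}.
\end{equation}
We view $g_Q$ as a function on $Q$, depending on the first coordinate if $u\in X$ and on the second if $u\in Y$. We require
\begin{equation}\label{eqcarleson}
\Big\|\Big(\sum_{Q\subseteq Q_0}|g_Q|^2\one_Q\Big)^{1/2}\Big\|_{\LL^p}\lesssim_p|Q_0|^{1/p}\quad\text{for all }Q_0\in\mathcal C,\ 2\leq p<\infty .
\end{equation}

\begin{proposition}\label{propmodel}
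For paraproducts of either type, $\sum_{Q\in\mathcal C}|Q|\mathcal A_Q$ is bounded by a constant times the right hand side of \eqref{eqsparse}. The constant does not depend on $k,l$.
\end{proposition}

In the next two subsections we deduce \eqref{eqsparse} from this proposition. We will use that every $S\subseteq V$ is either contained in an edge or contains two distinct non-adjacent vertices.

\subsection{Decomposition of perfect dyadic kernels}
Here we follow \cite{KT}. For $\emptyset\neq S\subseteq V$ let $\mathbf h_{Q,S}$ be the product of $\one_{\widehat Q}$ and the Haar functions of the sides of $Q$ in the variables $z_v$, $v\in S$. The Haar expansion of $K$ is
$$ K=\sum_{Q}\sum_{S\neq\emptyset}\lambda_{Q,S}\,\ell(Q)^{2-N}\mathbf h_{Q,S},\qquad\lambda_{Q,S}:=|Q|^{-1}\int K\mathbf h_{Q,S}. $$
Applying \eqref{eqtesting} and \eqref{eqboundary} to the four children of $Q$ gives $|\lambda_{Q,S}|\lesssim1$. So if $S$ contains two non-adjacent vertices, its contribution to $\Lambda$ is controlled by \eqref{eqC} with $k=l=0$. If $S$ is contained in an edge $e$, then $\lambda_{Q,S}$ is a Haar coefficient of $b_e$. The contribution is then controlled by \eqref{eqNC} with $v\in S$, $k=0$, and $g_Q=\lambda_{Q,S}$. Condition \eqref{eqcarleson} follows from the dyadic square function estimate and the John-Nirenberg inequality.

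\subsection{Decomposition of continuous kernels}
Let $\varphi,\psi$ be the real, compactly supported, $\mathrm C^1$ scaling function and wavelet of an orthonormal multiresolution analysis, with $\int\varphi=1$, $\int\psi=0$, and $\sum_i\varphi(\cdot-i)=1$; see \cite{Dau}, \cite{Mey}. For a standard dyadic interval $I$ let $\varphi_I(x):=|I|^{-1}\varphi((x-\inf I)/|I|)$, and define $\psi_I$ in the same way. For $Q=I\times J$ let $\varphi_{Q,v}$ stand for $\varphi_I(z_v)$ if $v\in X$ and for $\varphi_J(z_v)$ if $v\in Y$, and likewise for $\psi_{Q,v}$. The letters $s,t$ denote powers of $2$. The orthogonal projections
$$ P_tf:=\sum_{|I|=t}|I|\Big(\int f\varphi_I\Big)\varphi_I,\qquad P'_tf:=\sum_{|I|=t}|I|\Big(\int f\psi_I\Big)\psi_I $$
satisfy $P_{t/2}=P_t+P'_t$ and $P_t=\sum_{s>t}P'_s$. The kernel of $P_t$ has integral $1$ in each variable.

Call a $\mathrm C^1$ function $\Phi$ on $\R^N$ \emph{$t$-adapted} if $|\Phi|+t|\nabla\Phi|\lesssim t^\gamma(t+\rho)^{2-N-\gamma}$. Since $\gamma<1$, polar coordinates in $\R^{N-2}$ show that such a function satisfies
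\begin{equation}\label{eqtail}
\pi_e\big(|\Phi|+t|\nabla\Phi|\big)\lesssim1,\qquad\pi_e\big(|\Phi|\min\{1,\rho/s\}\big)\lesssim(t/s)^\gamma\quad\text{for }s\geq t .
\end{equation}

\emph{Step 1. Separation of scales.}
Put $K_t:=(P_{t/2}^{\otimes N}-P_t^{\otimes N})K$. Then $K=\sum_tK_t$ in $\LL^2$. It is therefore enough to bound $\sum_t\int K_t\mathbf F$ uniformly over finite sets of scales $t$, and from now on all sums in $t$ run over such a set. We have
\begin{equation}\label{eqmarginal}
\pi_eK_t=(P'_t\otimes P'_t+P'_t\otimes P_t+P_t\otimes P'_t)b_e .
\end{equation}

The function $K_t$ is $t$-adapted. Where $\rho\geq Ct$ with $C$ large, this follows from \eqref{eqholder}, because $P_{t/2}^{\otimes N}-P_t^{\otimes N}$ annihilates constants. Elsewhere the values of $K_t$ and $t\nabla K_t$ have the form $t^{-N}\int K\Phi$. Here $\Phi$ is supported in some $\widehat Q$ with $\ell(Q)$ comparable to $t$, and $|\Phi|+t|\nabla\Phi|\lesssim1$. On $\widehat Q$ write $\Phi(z)=\Phi(z^e)+O(\rho(z)/t)$. Using \eqref{eqlocal} for the first term and \eqref{eqsize} for the second, we get $|\int K\Phi|\lesssim t^2$, as required.

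\emph{Step 2. Removal of the marginals.}
For each vertex $v$ choose an edge $e(v)\ni v$. For a dyadic rectangle $R=I\times J$ let $R^*$ be the smallest dyadic square containing it. For a dyadic square $Q$, a vertex $v$, and an edge $e=(u,v)\in X\times Y$, respectively, define
$$ \Psi_{Q,v}:=\psi_{Q,v}\prod_{w\neq v}\varphi_{Q,w},\qquad\Psi_{R,e}:=\psi_I(z_u)\psi_J(z_v)\prod_{w\notin e}\varphi_{R^*,w}. $$
Their coefficients are $\lambda_{Q,v}:=\int b_{e(v)}\,\pi_{e(v)}\Psi_{Q,v}$ and
$$ \lambda_{R,e}:=\int b\,(\psi_I\otimes\psi_J),\quad\text{where}\quad b=\begin{cases}b_e&\text{if }|I|=|J|,\\ b_e-b_{e(u)}&\text{if }|I|<|J|,\\ b_e-b_{e(v)}&\text{if }|I|>|J|.\end{cases} $$
Set
$$ \Pi_t:=\sum_{v\in V}\sum_{\ell(Q)=t}|Q|\lambda_{Q,v}\Psi_{Q,v}+\sum_{e\in E}\ \sum_{R:\,\min\{|I|,|J|\}=t}|R|\lambda_{R,e}\Psi_{R,e}. $$

All coefficients are $O(1)$ by the BMO conditions, and they decay with the eccentricity of $R$. To see this, let $|I|=t<s=|J|$ and $e(u)=(u,v')$. By \eqref{eqmarginal},
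$$ \lambda_{R,e}=\int K_t(z)\psi_I(z_u)\big(\psi_J(z_v)-\psi_J(z_{v'})\big)\,dz . $$
The difference in parentheses is $O(s^{-1}\min\{1,\rho/s\})$ and vanishes unless $z_v$ or $z_{v'}$ lies in $\operatorname{supp}\psi_J$. Hence $|\lambda_{R,e}|\lesssim(t/s)^\gamma$ by \eqref{eqtail}. The case $|I|>|J|$ is symmetric.

The terms of $\Pi_t$ with $\ell(R^*)=s$ thus have size $O((t/s)^\gamma s^{2-N})$, and differentiation costs a factor $O(1/t)$. They have bounded overlap and are supported where $\rho\lesssim s$. Summing in $s$ shows that $\Pi_t$ is $t$-adapted.

The function $\Psi_{R,e}$ has zero marginal on every edge other than $e$, and $\Psi_{Q,v}$ has zero marginal on every edge that misses $v$. Consequently, for $e=(u,v)$,
\begin{align*}
\pi_e\Pi_t={}&(P'_t\otimes P_t)b_{e(u)}+(P_t\otimes P'_t)b_{e(v)}+(P'_t\otimes P'_t)b_e\\
&+(P'_t\otimes P_t)(b_e-b_{e(u)})+(P_t\otimes P'_t)(b_e-b_{e(v)})=\pi_eK_t .
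\end{align*}
So $\eta_t:=K_t-\Pi_t$ is $t$-adapted and all its edge marginals vanish.

\emph{Step 3. Localization of $\eta_t$.}
For a dyadic square $Q$ consider the commuting projections $\mathsf p_w\Phi:=\varphi_{Q,w}\int\Phi\,dz_w$. They give Hoeffding's decomposition \cite{Hoe},
\begin{equation}\label{eqhoeffding}
\Phi=\sum_{S\subseteq V}\Phi^S,\qquad\Phi^S:=\prod_{w\in S}(1-\mathsf p_w)\prod_{w\notin S}\mathsf p_w\,\Phi .
\end{equation}
Let $\mathcal E_Q\Phi$ be the sum of $\Phi^S$ over those $S$, including $\emptyset$, that are contained in an edge. Since $\pi_e\Phi^S=0$ for $S\not\subseteq e$, the operator $\mathcal E_Q$ preserves all edge marginals. Also, for $S\subseteq e$ the function $\Phi^S$ is obtained by applying two projections to $(\pi_e\Phi)\prod_{w\notin e}\varphi_{Q,w}$. If $\Phi$ is supported in $\widehat{CQ}$, it follows that
\begin{equation}\label{eqextension}
\|\mathcal E_Q\Phi\|_\infty\lesssim\ell(Q)^{2-N}\max_e\|\pi_e\Phi\|_\infty,\qquad\|\nabla\mathcal E_Q\Phi\|_\infty\lesssim\ell(Q)^{2-N}\max_e\|\nabla\pi_e\Phi\|_\infty .
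\end{equation}

Fix $t$ and an edge $(u_0,v_0)$. The functions $\theta_Q:=|Q|\varphi_{Q,u_0}\varphi_{Q,v_0}$ form a partition of unity at each scale. Take a smooth $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\chi_s:=\chi(\rho/s)$ for $s\geq t$ and $\chi_{t/2}:=0$. For $\ell(Q)=s\geq t$ define
$$ \Phi_{Q,t}:=\theta_Q(\chi_s-\chi_{s/2})\eta_t+\sum_{\ell(Q')=s/2}\mathcal E_{Q'}(\theta_{Q'}\theta_Q\chi_{s/2}\eta_t)-\mathcal E_Q(\theta_Q\chi_s\eta_t). $$
This function is supported in $\widehat{CQ}$, and its edge marginals vanish. Each cutoff $\zeta=\theta_Q\chi_s$ or $\zeta=\theta_{Q'}\theta_Q\chi_{s/2}$ satisfies $|\zeta|+s|\nabla\zeta|\lesssim1$. By $\pi_e\eta_t=0$ and \eqref{eqtail},
$$ |\pi_e(\zeta\eta_t)|=\big|\pi_e\big((\zeta(z)-\zeta(z^e))\eta_t\big)\big|\lesssim(t/s)^\gamma,\qquad|\nabla\pi_e(\zeta\eta_t)|\lesssim1/t . $$
With \eqref{eqextension} we obtain
\begin{equation}\label{eqpieces}
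|\Phi_{Q,t}|\lesssim(t/s)^\gamma s^{2-N},\qquad|\nabla\Phi_{Q,t}|\lesssim t^{-1}s^{2-N}.
\end{equation}
The sum of $\Phi_{Q,t}$ over $t\leq\ell(Q)\leq s$ telescopes to $\chi_s\eta_t-\sum_{\ell(Q)=s}\mathcal E_Q(\theta_Q\chi_s\eta_t)$, which tends uniformly to $\eta_t$ as $s\to\infty$. Therefore $\sum_t\eta_t=\sum_Q\Phi_Q$, where $\Phi_Q:=\sum_{t\leq\ell(Q)}\Phi_{Q,t}$. Summing \eqref{eqpieces} in $t$ gives
\begin{equation}\label{eqmolecule}
|\Phi_Q|\lesssim\ell(Q)^{2-N},\qquad|\Phi_Q(z)-\Phi_Q(z')|\lesssim\ell(Q)^{2-N}\big(|z-z'|/\ell(Q)\big)^{\gamma/2}.
\end{equation}

\emph{Step 4. The cancellative part.}
Fix $C$ so large that $\widehat{CQ}$ contains the supports of $\Phi_Q$, $\Psi_{Q,v}$, and all $\Psi_{R,e}$ with $R^*=Q$. The square $CQ$ lies in a square $\widetilde Q$ of comparable size from one of the nine grids. After splitting the dyadic squares into boundedly many families, we may assume that $Q\mapsto\widetilde Q$ is injective and takes values in a single grid.

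Apply \eqref{eqhoeffding} to $\Phi_Q$ on the cube over $\widetilde Q$, now with $\mathsf p_w$ the average over the corresponding side of $\widetilde Q$. The terms with $S$ contained in an edge vanish. Every other $S$ contains non-adjacent vertices $u\neq v$, and $\Phi_Q^S$ has mean zero in $z_u$ and in $z_v$. Thus
$$ \Phi^S_Q=\sum_{k,l\geq0}\Delta^u_{\widetilde Q,k}\Delta^v_{\widetilde Q,l}\Phi^S_Q . $$
By \eqref{eqmolecule}, the summand is $O(2^{-\gamma\max\{k,l\}/2}\ell(Q)^{2-N})$. Its integral against $\mathbf F$ is therefore $O(2^{-\gamma\max\{k,l\}/2}|\widetilde Q|\mathcal A_{\widetilde Q})$, with $\mathcal A_{\widetilde Q}$ as in \eqref{eqC}. Proposition \ref{propmodel} and summation in $k,l$ now bound $\sum_t\int\eta_t\mathbf F$.

\emph{Step 5. The non-cancellative part.}
Sort the terms of $\sum_t\Pi_t$ by their vertex or edge, and by the three cases in the definition of $\lambda_{R,e}$. Within each group collect the terms belonging to the same square $Q$, where $R$ belongs to $R^*$. Each group becomes
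\begin{equation}\label{eqgroup}
\sum_Qg_Q(z_u)\,\ell(Q)\psi_{Q,v}\prod_{w\neq u,v}\varphi_{Q,w}
\end{equation}
for some adjacent $u,v$. For the terms $\Psi_{Q,v}$, the vertex $u$ is the other end of $e(v)$ and $g_Q=\lambda_{Q,v}\ell(Q)\varphi_{Q,u}$. For rectangles with $|I|\leq|J|$ we have $g_Q=\sum_R\lambda_{R,e}|I|\psi_I$, summed over the rectangles of the group with $R^*=Q$. For $|I|>|J|$ the two ends of the edge switch roles.

Since $|\Delta^v_{\widetilde Q,k}(\ell(Q)\psi_{Q,v})|\lesssim2^{-k}$, the integral of \eqref{eqgroup} against $\mathbf F$ is controlled by $\sum_k2^{-k}\sum_Q|\widetilde Q|\mathcal A_{\widetilde Q}$, with terms \eqref{eqNC} and $g_{\widetilde Q}:=g_Q$. It remains to check \eqref{eqcarleson}.

The functions $g_Q(z_u)\ell(Q)\psi_{Q,v}$ on $\R^2$ are disjoint blocks of the wavelet expansion of a single function $b$ with $\|b\|_{\mathrm{BMO}}\lesssim1$. The basis is either the usual isotropic one or the tensor basis $(\psi_I\otimes\psi_J)_{I,J}$. Both are unconditional in $\LL^p(\R^2)$ for $1<p<\infty$; see \cite{Mey}, the tensor case following by iteration of the one-dimensional square function estimate. The blocks with $\widetilde Q\subseteq Q_0$ do not change when $b$ is replaced by $(b-[b]_{Q_0})\one_{Q_0}$. By the Khintchine and John-Nirenberg inequalities, their square function has $\LL^p$ norm $O(|Q_0|^{1/p})$. Finally, $|g_Q|\one_{\widetilde Q}$ is bounded by a constant times the maximal function of its block in the variable $z_v$. The Fefferman-Stein inequality gives \eqref{eqcarleson}.

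\subsection{Reduction to a single tree}\label{subsecreduction}
We turn to Proposition \ref{propmodel}. The terms $\mathcal A_Q$ are subadditive in each function, so we assume $F_e\geq0$. A \emph{matching} is a set of pairwise disjoint edges.

\begin{proposition}\label{propmatching}
Let $E_0$ be a matching, $L\geq2$, and $\mathcal Q\subseteq\mathcal C$ a finite collection of squares contained in $Q_0\in\mathcal C$. Suppose that $F_e\leq1$ for $e\notin E_0$, and that $F_e\leq L$ and $[F_e]_Q\leq1$ for $e\in E_0$, $Q\in\mathcal Q$. Then, uniformly in $k,l$,
$$ \sum_{Q\in\mathcal Q}|Q|\mathcal A_Q\lesssim L^\varepsilon|Q_0|\quad\text{for every }\varepsilon>0 . $$
\end{proposition}

\begin{proof}[Proof of Proposition \ref{propmodel}, assuming Proposition \ref{propmatching}]
It suffices to sum over finitely many squares. Select the maximal ones. Whenever $Q_0$ has been selected, also select the maximal $Q\subseteq Q_0$ in $\mathcal C$ for which $[F_e^{r_e}]_Q>2|E|[F_e^{r_e}]_{Q_0}$ for some $e$. The selected squares form a sparse family. Assign each square to the smallest selected square containing it. By homogeneity, we then need to show that $\sum_{Q\in\mathcal Q}|Q|\mathcal A_Q\lesssim|Q_0|$ if all $Q\in\mathcal Q$ lie in $Q_0$ and satisfy $[F_e^{r_e}]_Q\leq1$ for all $e$.

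Write $F_e=\sum_{j\geq0}F_{e,j}$, where $F_{e,0}$ is the part of $F_e$ on $\{F_e\leq1\}$ and $F_{e,j}$ is the part on $\{2^{j-1}<F_e\leq2^j\}$. Then $2^{-j}F_{e,j}\leq1$. The function $2^{(j-1)(r_e-1)}F_{e,j}$ is at most $2^{jr_e}$ and has average at most $1$ on each $Q\in\mathcal Q$. For any matching $E_0$, Proposition \ref{propmatching} with $L=2\prod_e2^{j_er_e}$ yields
\begin{equation}\label{eqlevels}
\sum_{Q\in\mathcal Q}|Q|\mathcal A_Q\big((F_{e,j_e})_e\big)\lesssim|Q_0|\prod_{e\in E}2^{j_e(1+\varepsilon r_e)}\prod_{e\in E_0}2^{-j_er_e}.
\end{equation}
For small $\varepsilon_0>0$ the numbers $(1+\varepsilon_0)/r_e$ still sum to at most $1$ around each vertex. By the Birkhoff-von Neumann theorem, a nonnegative function with this property on the edges of a bipartite graph is a convex combination of indicators of matchings. The corresponding geometric mean of the bounds \eqref{eqlevels} is $|Q_0|\prod_e2^{j_e(\varepsilon r_e-\varepsilon_0)}$. This is summable in $(j_e)_e$ when $\varepsilon$ is small.
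\end{proof}

We begin the proof of Proposition \ref{propmatching}. Fix $0<\varepsilon<1$. It is enough to get the factor $L^{C\varepsilon}$ with $C$ depending only on the graph. By approximation with conditional expectations, we may assume that all $F_e$ are constant on the squares of $\mathcal C$ of one very small size. Treating the maximal members of $\mathcal Q$ separately, we may also assume $Q_0\in\mathcal Q$.

Let $\mathcal M$ be the maximal operator over all products of grid intervals contained in $Q_0$. On our step functions it dominates averages over horizontal and vertical grid segments. For $e\in E_0$ put $U_e:=\mathcal M(1+F_e)$. Put $U_v:=U_e$ if $v\in e\in E_0$, and $U_v:=1$ if $v$ is unmatched. As a function of $z$, each $U_e$ is evaluated at $z_e$, and we set $\mu:=\prod_{e\in E_0}U_e$. Boundedness of $\mathcal M$ on $\LL^{1/(1-\varepsilon)}$ gives
\begin{equation}\label{eqU}
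\big[(\mathcal MU_v)^{1/(1-\varepsilon)}\big]_{Q_0}^{1-\varepsilon}\lesssim L^\varepsilon .
\end{equation}

Call \emph{stopping squares} the maximal $Q\subseteq Q_0$ with $\sum_v[\mathcal MU_v]_Q>C_\varepsilon L^\varepsilon$. If $C_\varepsilon$ is large, they cover at most half of $Q_0$. Let $\mathcal T$ consist of the grid squares in $Q_0$ that lie in no stopping square and are at least as large as the smallest member of $\mathcal Q$. This is a finite tree with top $Q_0$. Let $\mathcal L(\mathcal T)$ be its set of leaves, that is, of squares outside $\mathcal T$ whose parents are in $\mathcal T$. Then
\begin{equation}\label{eqstopped}
[U_v]_Q\leq[\mathcal MU_v]_Q\lesssim L^\varepsilon\quad\text{for }v\in V,\ Q\in\mathcal T\cup\mathcal L(\mathcal T).
\end{equation}
It suffices to bound the sum over $\mathcal T$. We can then repeat the argument in the maximal squares of $\mathcal Q\setminus\mathcal T$ and sum a geometric series.

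\begin{proposition}[Single tree estimate]\label{proptree}
For each $u\in V$, uniformly in $k\geq0$,
$$ S_{u,k}:=\sum_{Q\in\mathcal T}|Q|\big[|d^u_{Q,k}|^2U_u^{-2}\mu\big]_{\widehat Q}\lesssim L^{C\varepsilon}|Q_0| . $$
\end{proposition}

This implies Proposition \ref{propmatching}. In \eqref{eqC} no edge contains both $u$ and $v$, so the product of the remaining functions is at most $\mu/(U_uU_v)$. By the Cauchy-Schwarz inequality, $\sum_{\mathcal T}|Q|\mathcal A_Q\leq(S_{u,k}S_{v,l})^{1/2}$. In \eqref{eqNC} the remaining product is at most $\mu/U_v$, so
$$ \sum_{Q\in\mathcal T}|Q|\mathcal A_Q\leq S_{v,k}^{1/2}\Big(\sum_{Q\in\mathcal T}|Q|\big[|g_Q(z_u)|^2\mu\big]_{\widehat Q}\Big)^{1/2}. $$
The factors of $\mu$ depend on disjoint sets of variables. By \eqref{eqstopped}, the last sum is at most a constant times $L^{|E|\varepsilon}\int_{Q_0}U_u\sum_{Q\subseteq Q_0}|g_Q|^2\one_Q$. This is $O(L^{(|E|+1)\varepsilon}|Q_0|)$ by H\"older's inequality, \eqref{eqU}, and \eqref{eqcarleson}.

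\section{Proof of the single tree estimate}\label{sectree}

By symmetry we assume $u\in X$. If $(u,u')\in E_0$, put $H:=F_{(u,u')}$. If $u$ is unmatched, put $H:=1$. Let $w$ range over the neighbors of $u$ that are not matched to $u$, and write $F_w:=F_{(u,w)}$. Thus $0\leq H\leq L$ and $0\leq F_w\leq1$.

\subsection{Rectangles and weights}
Write $Q_0=I_0\times J_0$. Cut each $Q=I^*\times J\in\mathcal T\cup\mathcal L(\mathcal T)$ into the $2^k$ rectangles $R=I\times J$ with $|I|=2^{-k}|I^*|$. Equip $R$ with the following weights, where $I',J'$ range over grid intervals:
\begin{gather*}
\alpha(x):=2\max_{J\subseteq J'\subseteq J_0}[1+H(x,y)]_{y\in J'},\qquad\beta(y):=2\max_{I\subseteq I'\subseteq I_0}[1+H(x,y)]_{x\in I'},\\
\omega_w(y):=\max_{I^*\subseteq I'\subseteq I_0}[U_w(x,y)]_{x\in I'} .
\end{gather*}
On $R$ we have $2\leq\alpha,\beta\leq\min\{4L,4U_u\}$, and \eqref{eqstopped} gives $[\omega_w]_J\lesssim L^\varepsilon$.

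A \emph{state} is a rectangle together with weights $\alpha,\beta,\omega_w$. If $Q\in\mathcal T$, the four quarters of $R$ are rectangles belonging to children of $Q$. We pass from $R$ to its quarters by three kinds of moves.
\begin{itemize}
\item[(H)] Halve $I$ and keep the weights.
\item[(V)] In each resulting state halve $J$ and keep the weights.
\item[(U)] In each quarter update the weights to its own. This can only increase them.
\end{itemize}
Owing to the factors $2$, every state that occurs satisfies
\begin{equation}\label{eqschur}
[H(x,y)]_{y\in J}\leq\alpha(x),\qquad[H(x,y)]_{x\in I}\leq\beta(y).
\end{equation}

For a function $\mathcal B$ of the state, let $\delta\mathcal B$ be its average over the outcomes of a move minus its value before the move. Let $\sum_{\mathrm H},\sum_{\mathrm V},\sum_{\mathrm U}$ denote sums over all moves of one kind, each weighted by the area of its rectangle divided by $|Q_0|$. Let $\sum_{\mathrm{fin}}$ be the similarly weighted sum over the rectangles belonging to leaves. These partition $Q_0$. If $\mathcal B\geq0$, telescoping gives
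\begin{equation}\label{eqtelescoping}
\sum\nolimits_{\mathrm H}\delta\mathcal B+\sum\nolimits_{\mathrm V}\delta\mathcal B+\sum\nolimits_{\mathrm U}\delta\mathcal B\leq\sum\nolimits_{\mathrm{fin}}\mathcal B .
\end{equation}
For instance, $\mathcal B_0:=[\alpha]_I+[\beta]_J$ has $\delta\mathcal B_0=0$ under (H) and (V), so
\begin{equation}\label{eqB0}
\sum\nolimits_{\mathrm U}\delta\mathcal B_0\leq\sum\nolimits_{\mathrm{fin}}\mathcal B_0\leq8[U_u]_{Q_0}\lesssim L^\varepsilon .
\end{equation}

In a given state, $\LL^2(I)$ and $\LL^2(J)$ are the finite-dimensional spaces of real step functions with normalized measure. We identify operators with their kernels with respect to these measures. We write $\preceq$ for the order of symmetric operators, $\circ$ for the pointwise product of kernels, and $A^{\circ n}$ for a pointwise power. By Schur's product theorem, pointwise multiplication by a positive semidefinite kernel preserves $\preceq$. Define
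\begin{gather*}
A(x,x'):=c_0L^{-\varepsilon}\Big(1+\sum_w[F_w(x,y)F_w(x',y)\omega_w(y)]_{y\in J}\Big),\\
M(x,y):=\alpha(x)^{-1/2}H(x,y)\beta(y)^{-1/2},\\
\Gamma:=MM^*,\qquad B:=\alpha^{1/2}A\,\alpha^{1/2},\qquad W:=\alpha^{1/2}A^{\circ n}\alpha^{1/2}.
\end{gather*}
The constant $c_0>0$ is chosen so that $0\leq A(x,x')\leq1$ in all states. The operators $A,\Gamma,B,W$ are positive semidefinite. Schur's test and \eqref{eqschur} give $\|M\|\leq1$. Choose a step function $a$ on $I$, with values in a Euclidean space, such that $a(x)\cdot a(x')=A(x,x')^n$. Then $|a|\leq1$.

For a vector-valued function $f$ on $I$ define the seminorm $\mathcal N(f)$ by
$$ \mathcal N(f)^2:=\big[\beta(y)^{-1}\,|\langle H(x,y)f(x)\rangle_{x\in I}|^2\big]_{y\in J}. $$
We claim that Proposition \ref{proptree} follows from
\begin{equation}\label{eqgoal}
\sum\nolimits_{\mathrm H}\mathcal N(a)^2\lesssim L^{3\varepsilon}.
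\end{equation}
Indeed, consider the part of $S_{u,k}$ coming from $Q=I^*\times J$ and $z_u\in I$. Write $y$ for $z_{u'}$, or for a dummy variable if $u$ is unmatched. We have
$$ U_u^{-2}\mu\leq4\beta(y)^{-1}\prod_{e\in E_0,\ e\not\ni u}U_e . $$
If an edge in this product ends at one of the vertices $w$, averaging in its other variable gives at most $\omega_w(z_w)$. Otherwise its variables do not occur in $d^u_{Q,k}$, and it contributes $O(L^\varepsilon)$. For unmatched $w$ we have $\omega_w=1$. Up to a factor $O(L^{|E|\varepsilon}|R|)$, we are left with
$$ \Big[\beta(y)^{-1}\Big\langle H(x,y)\prod_wF_w(x,z_w)\Big\rangle_{x\in I}^2\prod_w\omega_w(z_w)\Big]_{y\in J,\ z_w\in J}. $$
Expanding the square and averaging in all $z_w$ produces the kernel $\prod_w[F_w(x,\cdot)F_w(x',\cdot)\omega_w]_J$. It has at most $n$ factors, so it is $\preceq(L^\varepsilon/c_0)^nA^{\circ n}$. The last display is therefore $O(L^{n\varepsilon}\mathcal N(a)^2)$, and the claim follows.

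\subsection{Two auxiliary Bellman functions}
In a move (V), let $O_\pm$ be the values of an operator $O$ in the two new states. Put $\bar O:=(O_++O_-)/2$ and $\dot O:=(O_+-O_-)/2$. Note that $\bar A=A$, $\bar B=B$, and $\bar\Gamma=\Gamma$.

The first function is the four-cycle energy of \cite{Kov2},
$$ \mathcal B_1:=\|MM^*\|_{\HS}^2=\|M^*M\|_{\HS}^2\leq L^4 . $$
Its increment is $\|M^*\mathbf h_IM\|_{\HS}^2$ under (H) and $\|\dot\Gamma\|_{\HS}^2$ under (V). It is an average of products of four values of $M$, and under (U) we have $|\delta M|\leq L(\delta\alpha+\delta\beta)$. Hence $\delta\mathcal B_1\geq-4L^4\delta\mathcal B_0$ in that move. From \eqref{eqtelescoping} and \eqref{eqB0} we get
\begin{equation}\label{eqB1}
\sum\nolimits_{\mathrm H}\|M^*\mathbf h_IM\|_{\HS}^2+\sum\nolimits_{\mathrm V}\|\dot\Gamma\|_{\HS}^2\lesssim L^5 .
\end{equation}

The second function depends on $\tau>0$:
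$$ \mathcal B_2:=\tr\big(B-\tau\log(1+B/\tau)\big),\qquad0\leq\mathcal B_2\leq\tr B\leq\mathcal B_0 . $$
The function $s\mapsto s-\tau\log(1+s/\tau)$ is convex and increasing on $[0,\infty)$ and vanishes at $0$. Its trace is thus convex and monotone on positive semidefinite operators, and depends only on their nonzero eigenvalues. We can write $B(x,x')=\vartheta(x)\cdot\vartheta(x')$ with
$$ \vartheta(x):=\big(c_0L^{-\varepsilon}\alpha(x)\big)^{1/2}\big(1,(F_w(x,\cdot)\omega_w^{1/2})_w\big)\in\R\oplus\bigoplus_w\LL^2(J). $$
So $B$ has the same nonzero eigenvalues as $[\vartheta(x)\otimes\vartheta(x)]_{x\in I}$. The latter operator is the mean of its values on the two halves of $I$, and it increases with $\alpha$. The operator $B$ itself increases with $\omega_w$. Consequently $\delta\mathcal B_2\geq0$ under (H) and (U).

For (V), work in an orthonormal eigenbasis of $B$, with eigenvalues $\lambda_i\in[0,4L]$. With $O:=(\tau+B)^{-1/2}\dot B(\tau+B)^{-1/2}$ we have
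$$ \delta\mathcal B_2=-\frac\tau2\log\det(1-O^2)\geq\frac\tau2\tr O^2=\frac12\sum_{i,j}\frac{\tau\,\dot B_{ij}^2}{(\tau+\lambda_i)(\tau+\lambda_j)}. $$
Put $\sigma:=L^{-5}$. Apply \eqref{eqtelescoping} for each of the $O(\log L)$ values $\tau=\sigma,2\sigma,4\sigma,\ldots$ not exceeding $9L$. For each pair $i,j$, one of them satisfies $\tau\leq\sigma+\lambda_i+\lambda_j<2\tau$. Therefore
\begin{equation}\label{eqB2}
\sum\nolimits_{\mathrm V}q\lesssim L^\varepsilon\log L,\qquad\text{where}\quad q:=\sum_{i,j}\frac{\dot B_{ij}^2}{\sigma+\lambda_i+\lambda_j}.
\end{equation}
We will use this through the symmetric operator $Z$ with entries $\dot B_{ij}/(\sigma+\lambda_i+\lambda_j)$. It satisfies
\begin{equation}\label{eqlyapunov}
\dot B=BZ+ZB+\sigma Z,\qquad\tr(ZBZ)\leq q,\qquad\|\sigma Z\|_{\HS}^2\leq\sigma q .
\end{equation}

\subsection{The resolvent Bellman function}
For $0<c\leq1/4$ define
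$$ \mathcal R:=(1-c\Gamma)^{-1},\qquad\mathcal B_3:=\tr(W\mathcal R). $$
Then $1\preceq\mathcal R\preceq\frac43$ and $0\leq\mathcal B_3\leq\frac43\mathcal B_0$. Completing squares, first in $\zeta$ and then in $\xi$, shows that
\begin{equation}\label{eqvariational}
\mathcal B_3=\max_{\xi,\zeta}\Big[\alpha(x)\big(2a(x)\cdot\xi(x)-|\xi(x)|^2\big)-\beta(y)|\zeta(y)|^2+2\sqrt c\,H(x,y)\,\xi(x)\cdot\zeta(y)\Big]_{I\times J}.
\end{equation}
The maximizers are
$$ \xi_c=(1-c\mathcal P)^{-1}a,\qquad\zeta_c=\sqrt c\,\beta^{-1}[H\xi_c]_{x\in I},\qquad\text{where }\mathcal P:=\alpha^{-1/2}\Gamma\alpha^{1/2}=\alpha^{-1}H\beta^{-1}H^* . $$
By \eqref{eqschur}, $\mathcal P$ is a contraction on vector-valued $\LL^\infty$. Hence $|\xi_c|,|\zeta_c|\leq4/3$.

\emph{Move} (H). On both halves of $I$ use the restrictions of $a$ and $\xi_c$ in \eqref{eqvariational}, and optimize only $\zeta$. For fixed $\xi$, the terms involving $\zeta$ have maximum $c[\beta^{-1}|[H\xi]_{x\in I}|^2]_J$. The averages of $H\xi_c$ over the two halves are $[H\xi_c]_{x\in I}\pm\langle H\xi_c\rangle_{x\in I}$. Thus
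\begin{equation}\label{eqmoveH}
\delta\mathcal B_3\geq c\,\mathcal N(\xi_c)^2 .
\end{equation}

\emph{Move} (U). First increase $\alpha,\beta$, and use the old, bounded maximizers in \eqref{eqvariational}. Then increase $\omega_w$. This increases $A$, and hence $W$, in the order $\preceq$. We obtain
\begin{equation}\label{eqmoveU}
\delta\mathcal B_3\geq-C\,\delta\mathcal B_0 .
\end{equation}

\emph{Move} (V). We have the identity
\begin{equation}\label{eqthreeterms}
\delta\mathcal B_3=\tr\big((\bar W-W)\bar{\mathcal R}\big)+\tr\big(W(\bar{\mathcal R}-\mathcal R)\big)+\tr(\dot W\dot{\mathcal R}).
\end{equation}
The kernel of $\bar W-W$ is pointwise nonnegative, by convexity of $s\mapsto s^n$ on $[0,\infty)$. So are the kernels of $\mathcal R_\pm=\sum_jc^j\Gamma_\pm^j$. The first term in \eqref{eqthreeterms} is therefore nonnegative.

Next, $\mathcal R^{-1}$ is the mean of $\mathcal R_+^{-1}$ and $\mathcal R_-^{-1}$. This gives
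$$ \mathcal R=\mathcal R_+\bar{\mathcal R}^{-1}\mathcal R_-=\bar{\mathcal R}-\dot{\mathcal R}\bar{\mathcal R}^{-1}\dot{\mathcal R}. $$
So the second term is at least $\frac34\mathcal G$, where $\mathcal G:=\tr(\dot{\mathcal R}W\dot{\mathcal R})$.

For the third term write
$$ \dot W=\dot B\circ\Omega,\qquad\Omega:=\sum_{j=0}^{n-1}A_+^{\circ j}\circ A_-^{\circ(n-1-j)}. $$
The kernel $\Omega$ is positive semidefinite and takes values in $[0,n]$. Write $\Omega(x,x')=o(x)\cdot o(x')$. Since $A_\pm\preceq2A$, we have $B\circ\Omega\preceq n2^{n-1}W$. Now insert \eqref{eqlyapunov}. The kernel of $BZ$ is $\vartheta(x)\cdot(Z\vartheta)(x')$, so by the Cauchy-Schwarz inequality
\begin{align*}
\big|\tr\big(((BZ)\circ\Omega)\dot{\mathcal R}\big)\big|&=\big|\big[\dot{\mathcal R}(\vartheta\otimes o)\cdot\big((Z\vartheta)\otimes o\big)\big]_I\big|\\
&\leq\Big(\tr\big(\dot{\mathcal R}(B\circ\Omega)\dot{\mathcal R}\big)\Big)^{1/2}\big(n\tr(ZBZ)\big)^{1/2}\lesssim(\mathcal Gq)^{1/2}.
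\end{align*}
The term with $ZB$ has the same value, by transposition. Since $\dot{\mathcal R}=c\mathcal R_+\dot\Gamma\mathcal R_-$, the term with $\sigma Z$ is at most
$$ n\|\sigma Z\|_{\HS}\|\dot{\mathcal R}\|_{\HS}\lesssim q+\sigma\|\dot\Gamma\|_{\HS}^2 $$
in absolute value. Absorbing $(\mathcal Gq)^{1/2}$ with the help of $\frac34\mathcal G$, we conclude that
\begin{equation}\label{eqmoveV}
\delta\mathcal B_3\geq-C\big(q+\sigma\|\dot\Gamma\|_{\HS}^2\big).
\end{equation}

The constants in \eqref{eqmoveU} and \eqref{eqmoveV} depend only on $n$. Insert \eqref{eqmoveH}, \eqref{eqmoveU}, and \eqref{eqmoveV} into \eqref{eqtelescoping}, and use \eqref{eqB0}, \eqref{eqB1}, and \eqref{eqB2}. The result is
\begin{equation}\label{eqB3}
\sum\nolimits_{\mathrm H}\mathcal N(\xi_c)^2\lesssim c^{-1}L^{2\varepsilon}\quad\text{for all }0<c\leq1/4 .
\end{equation}

\subsection{Extrapolation to $c=0$}
Estimate \eqref{eqgoal} concerns $a=\xi_0$, where \eqref{eqB3} says nothing. Put $\nu:=\lceil3/\varepsilon\rceil$ and $c:=L^{-\varepsilon}/(4\nu)$. The partial fraction identity
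$$ \sum_{j=0}^\nu\binom\nu j\frac{(-1)^j}{1-js}=\frac{(-1)^\nu\,\nu!\,s^\nu}{(1-s)(1-2s)\cdots(1-\nu s)}, $$
applied with $s=c\mathcal P$, gives in each state
$$ a=\sum_{j=1}^\nu(-1)^{j+1}\binom\nu j\xi_{jc}+c^\nu\,\mathcal Pf,\qquad\text{with }|f|\leq\nu!\,(4/3)^\nu . $$
By \eqref{eqB3}, the functions $\xi_{jc}$ contribute $O(L^{3\varepsilon})$ to \eqref{eqgoal}. For the remainder observe that
$$ \beta^{-1/2}\langle H\,\mathcal Pf\rangle_{x\in I}=(M^*\mathbf h_IM)\,M^*(\alpha^{1/2}f). $$
Since $\|M\|\leq1$ and $\alpha\leq4L$, this implies $\mathcal N(\mathcal Pf)^2\lesssim L\|M^*\mathbf h_IM\|_{\HS}^2$. By \eqref{eqB1}, the remainder contributes $O(c^{2\nu}L^6)=O(1)$.

We have proved \eqref{eqgoal}. With it we have Propositions \ref{proptree}, \ref{propmatching}, and \ref{propmodel}, Estimate \eqref{eqsparse}, and Part (a) of Theorem \ref{thmmain}.

\section{Discussion of the exponent range}\label{secrange}

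\subsection{A counterexample}
We prove Part (c) of Theorem \ref{thmmain} with a variant of the example given for $m=1$ in \cite{KT}. If \eqref{eqrange} fails, then $\sum_{e\ni u}1/p_e=1$ for some vertex $u$, say $u\in X$, and all other exponents are infinite. In the perfect dyadic case let $\chi:=\one_{[0,1)}$. In the continuous case let $\chi$ be smooth, with $\one_{[0,1)}\leq\chi\leq\one_{[-1,2]}$. For a positive integer $\nu$ put
$$ K(z):=\sum_{j=0}^{\nu-1}2^{j(N-2)}\sum_{i=0}^{2^j-1}\ \prod_{v\in X}\chi(2^jz_v)\prod_{v\in Y}\chi(2^jz_v-i). $$
The $j$-th layer is $O(2^{j(N-2)})$ and is supported where $\rho\lesssim2^{-j}$. In the continuous case its gradient is $O(2^{j(N-1)})$. So $K$ belongs to the required class, uniformly in $\nu$.

The integral of the $j$-th layer over $\widehat Q$ is $O((2^j\ell(Q))^{N-2}|Q|)$ if $2^{-j}\geq\ell(Q)$, and $O(2^{-j}\ell(Q))$ otherwise. Summing in $j$ gives \eqref{eqlocal}, again uniformly.

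Now take $F_e:=\one_{[0,2^{-\nu})\times[0,1)}$ for $e\ni u$ and $F_e:=\one_{[0,1)^2}$ for the other edges. Each layer contributes at least $2^{-\nu}$ to the form. Hence
$$ \Lambda\big((F_e)_{e\in E}\big)\geq\nu2^{-\nu}=\nu\prod_{e\in E}\|F_e\|_{\LL^{p_e}}, $$
which proves Part (c).

The last assertion of Theorem \ref{thmsparse} also follows. If $\sum_{e\ni u}1/r_e>1$, we can choose $p_e>r_e$ with $\sum_{e\ni u}1/p_e=1$ and $p_e=\infty$ for $e\not\ni u$. Then \eqref{eqsparse} would imply an estimate that we have just disproved.

\subsection{Convolution kernels}
\begin{proof}[Proof of Corollary \ref{cortwisted}]
It suffices to consider smooth compactly supported functions. By a smooth truncation and dominated convergence, we may assume that $\widehat\kappa$ has compact support away from the origin. Then $\kappa$ is smooth and bounded. The standard estimates $|\kappa(x)|\lesssim|x|^{-2}$ and $|\nabla\kappa(x)|\lesssim|x|^{-3}$ hold uniformly in the truncation. Let $\chi$ be a bump function equal to $1$ near the origin, and put
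$$ K:=\kappa(x_1-x_2,y_1-y_2)\chi(x_1/s)\chi(x_2/s)\chi(y_1/s)\chi(y_2/s). $$
This is a continuous kernel uniformly in $s$, because $\rho\lesssim s$ on its support. For large $s$ the cutoffs do not affect the form.

On $Q$, the function $T_e(\one_Q,\ldots,\one_Q)$ is a bounded function times the convolution of a reflection of $\kappa$ with a bounded function supported in $Q$. Plancherel's theorem and the Cauchy-Schwarz inequality give \eqref{eqlocal}. It remains to apply Theorem \ref{thmmain} to the graph of \eqref{eqtwisted} and to the four-cycle.
\end{proof}

\section{Necessity of the testing conditions}\label{secnecessity}

We first show that \eqref{eqtesting} and \eqref{eqlocal} are equivalent. The argument is classical, and its dyadic version appears in \cite{KT}. For each admissible $Q$ and each $e\in E$ we claim that there is a constant $c_Q$ such that
\begin{equation}\label{eqconstant}
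\big\|b_e-T_e(\one_Q,\ldots,\one_Q)-c_Q\big\|_{\LL^1(Q)}\lesssim|Q| .
\end{equation}

On $Q$, the difference $b_e-T_e(\one_Q,\ldots,\one_Q)$ equals $\pi_e(K\one_{\R^N\setminus\widehat Q})$. If $K$ is perfect dyadic, this is constant on $Q$. Indeed, $\widehat Q$ is the only dyadic cube that projects onto $Q$ and meets $D$. If $K$ is continuous, fix a large $C$. The contribution of $\widehat{CQ}\setminus\widehat Q$ is controlled by \eqref{eqboundary}. Outside $\widehat{CQ}$, moving $z_e$ to the center of $Q$ changes $K$ by $O(\ell(Q)^\gamma\rho^{2-N-\gamma})$. The integral of this error in the other variables is $O(1)$. This proves \eqref{eqconstant}.

By \eqref{eqconstant}, the mean oscillations of $b_e$ and of $T_e(\one_Q,\ldots,\one_Q)$ over $Q$ differ by $O(1)$. The mean of the latter function over $Q$ is $\Lambda(\one_Q,\ldots,\one_Q)/|Q|$. The average of the absolute value of a function is comparable to its mean oscillation plus the absolute value of its mean. Hence \eqref{eqtesting} and \eqref{eqlocal} are equivalent.

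\begin{proof}[Proof of Theorem \ref{thmmain} (b)]
Fix $e$ and $Q$, and take $F_{e'}=\one_Q$ for $e'\neq e$. Choose $F_e$ with $|F_e|=\one_Q$ so that $F_e\,T_e(\one_Q,\ldots,\one_Q)\geq0$. Then \eqref{eqestimate} becomes \eqref{eqlocal}, which implies \eqref{eqtesting}.
\end{proof}

\end{document}
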